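\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmaa}{Theorem A$'$}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CR}{{\mathcal R}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{spec}

\begin{document}
\title[Positive Lyapunov exponents over arbitrary dynamics]
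{Positive Lyapunov Exponents for Typical Analytic Szeg\H o and Schr\"odinger Cocycles over Arbitrary Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the large coupling theorem of Herman and Sorets--Spencer needs no assumption on the base dynamics if the analytic potential is typical. Let $T$ be any measurable map of $\T^d$, $d\geq2$, preserving Lebesgue measure. For almost every real analytic $v$, the Schr\"odinger cocycle has Lyapunov exponent $\int\ln|E-\lambda v|+O(\lambda^{-c})$ at all energies $E$ and all large couplings $\lambda$. The analogous formula holds for Szeg\H o cocycles. At every nonzero coupling, the finite scale exponents converge at a uniform power rate, so the exponent is continuous. These statements hold simultaneously along finite dimensional families of base maps. For Lipschitz ergodic maps with Diophantine orbits we also obtain Anderson localization. The main tool is a perturbation of the potential by trigonometric polynomials of low degree which vanish on whole orbit segments.
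\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Over a torus translation, an analytic potential with a large coupling has a positive Lyapunov exponent at every energy. This paper asks how much of that fact is due to the translation. For typical analytic potentials of at least two variables, we find that the base map plays no role.

\subsection{\textbf{Cocycles and their Lyapunov exponents}}
Let $T$ preserve a probability measure $\mu$ on $X$, and let $A:X\to SL(2,\C)$ be bounded and measurable. Put $A_n(x)=A(T^{n-1}x)\cdots A(x)$ and
$$L_n(T,A)=\frac1n\int_X\ln\|A_n\|\,d\mu,\qquad L(T,A)=\lim_{n\to\infty}L_n(T,A)=\inf_nL_n(T,A).$$
The number $L(T,A)\geq0$ is the Lyapunov exponent. We do not assume that $T$ is ergodic or invertible unless we say so.

\subsection{\textbf{Positivity for Schr\"odinger cocycles}}
The cocycle
$$A^{(E-\lambda v)}(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix}$$
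generates the solutions of $H_xu=Eu$, where
$$(H_xu)(n)=u(n+1)+u(n-1)+\lambda v(T^nx)u(n).$$
When $\lambda$ is large, most of these matrices are strongly hyperbolic. A long product can nevertheless undo the growth of the preceding one. The difficulty is to exclude such cancellations at all scales and \emph{all} energies.

\subsubsection{\textbf{Torus translations}}
Herman \cite{herman} proved uniform positivity at large coupling for trigonometric polynomials. Nonconstant analytic potentials were treated by Sorets and Spencer \cite{ss} for one frequency, and by Bourgain and Goldstein \cite{bg}, Goldstein and Schlag \cite{gs} and Bourgain \cite{b1} for several. See \cite{dk,hm} for the asymptotics in $\lambda$, and \cite{gs,bj,b1} for continuity of the exponent. All these proofs rest on subharmonicity in the phase.

Without analyticity the situation is delicate. Chan \cite{chan} obtained uniform positivity for one frequency by varying both the frequency and a $C^3$ potential. Wang and Zhang \cite{wz} proved it for $C^2$ potentials of cosine type. It fails for generic continuous potentials \cite{bdj}, and the exponent of smooth cocycles can be discontinuous \cite{wy}.

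\subsubsection{\textbf{Other special base maps}}
For Diophantine skew-shifts there is a perturbative theory \cite{bgs,wpp}. For hyperbolic maps, uniform positivity has been obtained from strong expansion \cite{bje}, from monotonicity of the potential \cite{z2,chiem}, and for open dense sets of H\"older potentials \cite{adz}. Positivity for the derivative cocycle of the standard map at large parameters is the subject of \cite{oa}. Each of these arguments is built on the geometry of its base map.

\subsubsection{\textbf{Arbitrary base maps}}
The general results known to us leave out some energies. Avila \cite{avila} proved that positivity at a given energy is a dense property. Shamis and Spencer \cite{shs} proved large coupling bounds outside a small set of energies.

Theorem A$'$ below gives the sharp asymptotics at all energies, over any base map, for almost every analytic potential. The words ``almost every'' cannot be removed, by a theorem of Bochi and Fayad \cite{bf}; see Remark \ref{r.null}. Theorem B gives continuity in the same generality, and Theorem C gives localization.

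The use of coefficients of the sampling function as random parameters in a Wegner estimate \cite{wegner} is due to Chulaevsky \cite{ch} and Chulaevsky and Sodin \cite{cs}. They work with non-analytic functions, which can be changed near one point of an orbit while the other points are left alone. We replace such local perturbations by the parameter count of the polynomial method (compare \cite{dvir}): some trigonometric polynomial of degree about $n^{1/d}$ vanishes at any $n$ given points of $\T^d$.

\subsection{\textbf{Positivity for Szeg\H o cocycles}}\label{s.szego}
For a Verblunsky coefficient $f$ in the unit disk and a spectral parameter $e^{2\pi it}$, the Szeg\H o matrix is $M(f)U(t)$, where
$$M(f)=(1-|f|^2)^{-1/2}\begin{pmatrix}1&-\bar f\\-f&1\end{pmatrix},\qquad U(t)=\diag(e^{\pi it},e^{-\pi it}).$$
Zhang \cite{z1} proved positivity for all $t$ for the coefficients $\lambda e^{2\pi ih(x+n\alpha)}$, with $\alpha\in\T$ irrational, $h$ analytic and not affine, and $\lambda$ near $1$. We consider the coefficients
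\begin{equation}\label{e.verb}
f_n=\lambda e^{2\pi is_n},\qquad s_{n+1}=s_n+v(T^nx),\qquad 0<\lambda<1.
\end{equation}
The choice $v=h\circ T-h$ gives $\lambda e^{2\pi ih(T^nx)}$. We have
$$M(f_n)U(t)=U(s_{n+1}+t)^{-1}\big[U(v(T^nx)+t)M(\lambda)\big]U(s_n+t).$$
In the orthonormal basis $(1,-1)/\sqrt2$, $(i,i)/\sqrt2$, the matrix $U(s)$ is the rotation $R_s$ by the angle $\pi s$, and $M(\lambda)=\diag(\sigma,\sigma^{-1})$. So the Szeg\H o cocycle of \eqref{e.verb} has the same exponents $L_n$ and $L$ as
\begin{equation}\label{e.sz}
A^{(t,\sigma,v)}(x)=R_{v(x)+t}\diag(\sigma,\sigma^{-1}),\qquad \sigma=\sqrt{\frac{1+\lambda}{1-\lambda}}.
\end{equation}
As in \cite{z1}, the Szeg\H o and Schr\"odinger cases will share one proof.

\section{\textbf{Statement of main results}}

\subsection{\textbf{Typical analytic functions and admissible families}}
Fix $d\geq2$. We use the maximum norm on $\Z^d$ and the corresponding distance on $\T^d=\R^d/\Z^d$. The functions $e_k(y)=\cos2\pi k\cdot y+\sin2\pi k\cdot y$, $k\in\Z^d$, form a real orthonormal basis of $L^2(\T^d)$. Fix weights $a_k$ such that
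$$a_k\geq a_*^{1+|k|}\ \text{ for some }a_*>0,\qquad \sum_k|k|a_k<\infty.$$
Let $\PP$ be the law of
$$w=\sum_{k\in\Z^d}a_k\xi_ke_k,$$
where the $\xi_k$ are independent and uniform on $[-1,1]$. The main case is $a_k=\epsilon e^{-b|k|}$ with any $\epsilon,b>0$. Then $w$ is real analytic, and it can be made as small as we like on as wide a strip as we like.

\begin{definition}
An \emph{admissible family} consists of a probability space $(X,\mu)$, a measurable map $\varphi:X\to\T^d$, a compact set $\CP\subset\R^l$, and, for each $p\in\CP$, a $\mu$-preserving map $T_p$ and measurable maps $g_p:X\to\R$ and $B_p:X\to SL(2,\R)$. We require constants $C_0\geq1$ and $0<\theta\leq1$ such that $|g_p|\leq C_0$, $\|B_p\|\leq C_0$,
\begin{equation}\label{e.law}
\mu(\varphi^{-1}S)\leq C_0\Leb(S)^\theta\quad\text{for all Borel sets }S\subset\T^d,
\end{equation}
and such that $F_p=(\varphi,g_p,B_p)$ satisfies
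\begin{equation}\label{e.fam}
\dist\big(F_p(T_p^jx),F_{p'}(T_{p'}^jx)\big)\leq C_0^{j+1}|p-p'|^\theta\quad\text{for all }x,\ p,\ p'\text{ and }j\geq0.
\end{equation}
If $\CP$ is one point, we speak of a \emph{single system}.
\end{definition}

Throughout, the sampling function is
$$v=v_p=g_p+w\circ\varphi.$$
The map $B_p$ is used only in Theorem B. Here are the main examples.
\begin{enumerate}
\item[(i)] For a single system, \eqref{e.fam} is vacuous. So we may take $X=\T^d$, $\varphi=\mathrm{id}$, \emph{any} measurable $T$ preserving Lebesgue measure, and any bounded measurable $g$, for instance $g=0$.
\item[(ii)] We may take a family of such maps which is jointly Lipschitz in $(p,x)$, and a H\"older function $g$. Examples are the family of all translations, the family of all skew-shifts, and the standard maps with parameter in a compact interval.
\item[(iii)] We may replace $\T^d$ by a compact connected analytic manifold with a smooth volume. Any analytic $\varphi$ which has rank $d$ somewhere satisfies \eqref{e.law}, by the \L ojasiewicz inequality.
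\end{enumerate}

\subsection{\textbf{Szeg\H o cocycles}}
\begin{thma}
Fix an admissible family. There is $c>0$ such that for $\PP$-almost every $w$ there is $\sigma_0$ with
$$\Big|L(T_p,A^{(t,\sigma,v)})-\ln\sigma-\int_X\ln|\cos\pi(v+t)|\,d\mu\Big|\leq\sigma^{-c}$$
for all $p\in\CP$, $t\in\R$ and $\sigma\geq\sigma_0$. Moreover, there is $C=C(w)$ such that the Szeg\H o cocycle of \eqref{e.verb} satisfies
$$L\geq-\tfrac12\ln(1-\lambda)-C\qquad\text{for all }(p,t,\lambda)\in\CP\times\R\times(0,1).$$
\end{thma}

Over a Diophantine translation of $\T^d$, an analytic $w$ is a constant plus an analytic coboundary, and the constant can be absorbed in $t$. So Theorem A gives uniform positivity for the coefficients $\lambda e^{2\pi ih(x+n\alpha)}$ with $\lambda$ near $1$ and any measurable $h$, after an arbitrarily small analytic perturbation of $h$.

\subsection{\textbf{Schr\"odinger cocycles}}
\begin{thmaa}
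Fix an admissible family. There is $c>0$ such that for $\PP$-almost every $w$ there is $\lambda_0$ with
$$\Big|L(T_p,A^{(E-\lambda v)})-\int_X\ln|E-\lambda v|\,d\mu\Big|\leq\lambda^{-c}$$
for all $p\in\CP$, $E\in\R$ and $\lambda\geq\lambda_0$. Moreover, there is $C=C(w)$ such that
$$L(T_p,A^{(E-\lambda v)})\geq\ln\lambda-C\qquad\text{for all }(p,E,\lambda)\in\CP\times\R\times(0,\infty).$$
\end{thmaa}

In example (i) the function $g$ is arbitrary. So the conclusion holds for a prevalent set of analytic potentials, in the sense of \cite{hsy}, and in particular for a dense set. In example (ii), one null set and one threshold $\lambda_0$ serve all the maps of the family. In particular, no arithmetic condition appears.

\begin{remark}\label{r.null}
The null set is necessary, and it must depend on $T$. Let $v$ be any nonconstant analytic function on $\T^d$, and let $\nabla v(y_0)\neq0$. At the energy $E=\lambda v(y_0)$ the cocycle map is elliptic at $y_0$ and not constant near $y_0$. By \cite[Theorem 1 and the criterion preceding it]{bf}, its exponent vanishes for a residual set of automorphisms $T$ of $(\T^d,\Leb)$. Ergodicity is also residual. Hence there is an ergodic $T$ with $\min_EL(T,A^{(E-\lambda v)})=0$ for every integer $\lambda\geq1$.
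\end{remark}

\subsection{\textbf{Continuity}}
Both theorems follow from an estimate which holds at every coupling. We consider two cases.
\begin{itemize}
\item The \emph{rotation case}: $A=A^{(t,\sigma,v)}B_p$, with parameter $\omega=(p,t,\sigma)\in\CP\times\R\times[1,\infty)$. Put $m(\omega)=1+\ln\sigma$.
\item The \emph{Schr\"odinger case}: $A=A^{(E-\lambda v)}$, with parameter $\omega=(p,E,\lambda)\in\CP\times\R\times(0,\infty)$. Put $m(\omega)=1+|\ln\lambda|$.
\end{itemize}

\begin{thmb}
Fix an admissible family. Let $\kappa=\frac{d-1}{d}$ for a single system and $\kappa=\frac{d-1}{d+1}$ otherwise. In both cases above, for $\PP$-almost every $w$ there is $C$ such that
$$0\leq L_n(T_p,A)-L(T_p,A)\leq C\Big(\frac{\ln n}{n^\kappa}+\frac{m(\omega)}n\Big)$$
for all $n\geq2$ and all $\omega$. In particular, $L(T_p,A)$ is a continuous function of $\omega$.
\end{thmb}

With $\sigma=1$, this says that any admissible family of $SL(2,\R)$ cocycles has a continuous exponent after composition with one typical small analytic rotation. In contrast, as a function on the space of continuous cocycles, the exponent is discontinuous at every nonuniformly hyperbolic one \cite{bochi}.

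\subsection{\textbf{Anderson localization}}
Localization needs some arithmetic condition, since it fails for Liouville translations. We impose the condition on a single orbit.

\begin{definition}
An orbit $x_j=T^jx$, $j\in\Z$, in $\T^d$ is \emph{Diophantine} if there are $0<c_0<1$ and $C$ such that
\begin{enumerate}
\item[(D1)] $\big|\#\{j\in I:x_j\in S\}-|I|\Leb(S)\big|\leq CN^{1-c_0}$ for all $N\geq1$, all integer intervals $I\subset[-N,N]$ and all cubes $S\subset\T^d$;
\item[(D2)] $\dist(x_i,x_j)\geq C^{-1}(|i|+|j|)^{-C}$ for all $i\neq j$.
\end{enumerate}
\end{definition}

All orbits of Diophantine translations and skew-shifts are Diophantine. Almost all orbits are Diophantine if Lipschitz observables have polynomial decay of correlations and $\Leb\{x:\dist(x,T^jx)\leq r\}\leq Cj^Cr^c$ for $j\geq1$. This follows from Chebyshev's inequality and the Borel--Cantelli lemma, and it covers all ergodic toral automorphisms.

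\begin{thmc}
Let $T$ be an ergodic Lipschitz homeomorphism of $(\T^d,\Leb)$, let $g$ be H\"older, and let $v=g+w$. Fix $\lambda>0$ and a point $x$ with a Diophantine orbit. For $\PP$-almost every $w$, the operator $H_x$ has pure point spectrum in $\{E:L(T,A^{(E-\lambda v)})>0\}$, with exponentially decaying eigenfunctions.
\end{thmc}

Theorem A$'$, Theorem C and Fubini's theorem give the following.

\begin{corollary}
In the setting of Theorem C, suppose that almost every orbit is Diophantine. Then for $\PP$-almost every $w$ there is $\lambda_0$ such that, for almost every $\lambda\geq\lambda_0$ and almost every $x$, the operator $H_x$ has an orthonormal basis of exponentially decaying eigenfunctions.
\end{corollary}

\subsection{\textbf{Outline of the paper}}
Section 3 contains the decoupling estimate, which involves no dynamics, and a lemma on cancellations in monotone matrix products. In Section 4 we combine them to prove Theorem B, and then Theorems A and A$'$. Section 5 proves Theorem C, and Section 6 is a discussion. The letters $C$ and $c$ denote positive constants which may change from line to line.

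\section{\textbf{Decoupling and resonances}}

\subsection{\textbf{Two elementary lemmas}}
For $D\geq1$, let $\CQ_D$ be the compact set of functions
$$Q(y)=\sum_{k\in\{0,\dots,D\}^d}q_ke^{2\pi ik\cdot y},\qquad q_k\in\C,\quad\max_k|q_k|=1.$$
The first lemma is a standard estimate of Remez--Cartan type.

\begin{lemma}\label{l.remez}
If $Q\in\CQ_D$ and $0<\delta\leq1$, then $\Leb\{|Q|<(\delta/4)^{dD}\}\leq dD\delta$.
\end{lemma}

\begin{proof}
Let $q(z)=q_*\prod_j(z-z_j)$ be a polynomial of degree at most $D$. Its coefficients are bounded by $2^D|q_*|\prod_j\max(1,|z_j|)$. If $|z|=1$ and $|z-z_j|\geq\delta$, then $|z-z_j|\geq\frac\delta2\max(1,|z_j|)$. So outside a subset of the circle of normalized measure at most $D\delta$, the value $|q(z)|$ is at least $(\delta/4)^D$ times the largest modulus of a coefficient. Apply this in each of the $d$ variables in turn, and use Fubini's theorem.
\end{proof}

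The second lemma says that $\PP$ is spread out along trigonometric polynomials of exponentially small size.

\begin{lemma}\label{l.shift}
There is $C_1\geq1$ with the following property. Let $D\geq1$, and let $P_1,\dots,P_K$ be real trigonometric polynomials with frequencies $|k|\leq D$ and with $\sum_i\|P_i\|_\infty\leq e^{-C_1D}$. Then every Borel set $\CE\subset C(\T^d,\R)$ satisfies
$$\PP(\CE)\leq3\sup_{f\in C(\T^d,\R)}\Leb\Big\{s\in[0,1]^K:f+\sum_is_iP_i\in\CE\Big\}.$$
\end{lemma}

\begin{proof}
Condition on the $\xi_k$ with $|k|>D$. The remaining $q=(2D+1)^d$ coordinates $\xi$ are uniform on $[-1,1]^q$, and we view $\CE$ as a subset of $\R^q$. Adding $\sum s_iP_i$ translates $\xi$ by a vector $z(s)$ whose coordinates have modulus at most $e^{-C_1D}/a_k$. This is at most $1/q$ if $C_1$ is large. Hence, for each $s$,
$$\Leb(\CE\cap[-1,1]^q)\leq\int_{[-1-1/q,\,1+1/q]^q}1_\CE(\xi+z(s))\,d\xi.$$
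Integrate in $s$ and use $(1+1/q)^q\leq3$.
\end{proof}

\subsection{\textbf{The decoupling estimate}}
Suppose that a resonance has small probability in $w$ for each fixed phase. We show that resonances at many phases occur together with a much smaller probability. The bound is a $K$th power, as if the phases were independent.

\begin{proposition}\label{p.dec}
Let $(Y,\nu)$ be a probability space, and let $y_1,\dots,y_N:Y\to\T^d$ and $\CR\subset Y\times\R^N$ be measurable. Let $K\geq1$ be an integer, $D=\lfloor(NK)^{1/d}\rfloor$, $\epsilon,\tau\in(0,1]$ and $\beta>0$. Assume that
\begin{enumerate}
\item[(i)] $\nu\{x:\min_j|Q(y_j(x))|<\tau\}\leq\epsilon$ for every $Q\in\CQ_D$;
\item[(ii)] $\Leb\{s\in[0,1]:(x,u+sb)\in\CR\}\leq\beta/\eta$ for all $x\in Y$, $u\in\R^N$, $0<\eta\leq1$ and $b\in[\eta,1]^N$.
\end{enumerate}
Put $S(w)=\{x:(x,w(y_1(x)),\dots,w(y_N(x)))\in\CR\}$. Then
$$\PP\{w:\nu(S(w))>2\epsilon\}\leq\Big(\frac{Ke^{CD}\beta}{\epsilon\tau^2}\Big)^K,$$
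where $C$ depends only on $d$ and $a_*$.
\end{proposition}

\begin{proof}
Call $\{y_1(x),\dots,y_N(x)\}$ the \emph{block} of $x$. Call $(x_1,\dots,x_K)\in Y^K$ \emph{separated} if for each $i$ there is $Q_i\in\CQ_D$ which vanishes on the blocks of $x_1,\dots,x_{i-1}$ and satisfies $|Q_i|\geq\tau$ on the block of $x_i$. Since $\CQ_D$ is compact, this is a closed condition on the points $y_j(x_i)$. So it is measurable. It does not involve $w$.

Let $x_1,\dots,x_{i-1}$ be arbitrary. Their blocks contain fewer than $NK<(D+1)^d$ points, so some $Q_i\in\CQ_D$ vanishes on all of them. By (i), this $Q_i$ works for every $x_i$ outside a set of measure at most $\epsilon$. Choosing the points successively, we obtain
\begin{equation}\label{e.many}
\nu(S)>2\epsilon\quad\Longrightarrow\quad\nu^K\{\text{separated tuples in }S^K\}\geq\epsilon^K.
\end{equation}

Now fix a separated tuple. Put
$$P_i=\zeta|Q_i|^2,\qquad\zeta=K^{-1}(D+1)^{-2d}e^{-C_1D}.$$
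These polynomials satisfy the hypothesis of Lemma \ref{l.shift}. Fix a continuous function $f$. The condition $x_i\in S(f+\sum_js_jP_j)$ does not involve $s_{i+1},\dots,s_K$, because $P_{i+1},\dots,P_K$ vanish on the block of $x_i$. On that block $\zeta\tau^2\leq P_i\leq1$. So for fixed $s_1,\dots,s_{i-1}$, assumption (ii) confines $s_i$ to a set of measure at most $\beta/(\zeta\tau^2)$. We integrate in the order $s_K,\dots,s_1$ and apply Lemma \ref{l.shift}. This gives
$$\PP\{w:x_1,\dots,x_K\in S(w)\}\leq3\big(\beta/(\zeta\tau^2)\big)^K.$$
Integrating over separated tuples and using \eqref{e.many}, we get
$$\epsilon^K\,\PP\{w:\nu(S(w))>2\epsilon\}\leq3\big(\beta/(\zeta\tau^2)\big)^K.\qedhere$$
\end{proof}

\subsection{\textbf{Resonances of monotone products}}\label{s.res}
Both kinds of cocycle have the form $A(x)=G(w(\varphi(x)))A^0(x)$, where $A^0$ is the cocycle for $w=0$ and
$$G(s)=R_s\quad\text{or}\quad G(s)=\begin{pmatrix}1&-\lambda s\\0&1\end{pmatrix}.$$
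Fix $x$, $\omega$ and $n\geq1$, and write $A^0_{(j)}=A^0(T_p^jx)$. For $u=(u_0,\dots,u_{2n-1})\in\R^{2n}$ let
$$\Pi(u)=G(u_{2n-1})A^0_{(2n-1)}\cdots G(u_0)A^0_{(0)}=\Pi_2\Pi_1,$$
where $\Pi_1$ contains the first $n$ steps and $\Pi_2$ the last $n$. Let $Z\subset\R^{2n}$ be the closed set where some entry of $\Pi$ vanishes. Using the maximum norm, put
$$\Delta(u)=\min\{\tfrac12,\dist(u,Z)\}.$$

In the Schr\"odinger case, the entries of $\Pi$ are, up to sign, the determinants $\det(E-H_J)$. Here $H_J$ is the restriction of the operator to $J$, and $J$ runs over $[0,2n-1]$ and the three intervals obtained by removing one or both endpoints. The empty determinant is $1$. Therefore
\begin{equation}\label{e.spec}
\Delta=\min\big\{\tfrac12,\ \lambda^{-1}\min_J\dist(E,\spec H_J)\big\}.
\end{equation}

\begin{lemma}\label{l.mono}
The following hold with an absolute constant $C$.
\begin{enumerate}
\item[(a)] If $0<r<\frac12$, $0<\eta\leq1$ and $b\in[\eta,1]^{2n}$, then
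$$\Leb\{s\in[0,1]:\Delta(u+sb)\leq r\}\leq Cnr/\eta.$$
\item[(b)] With $\lambda$ read as $1$ in the rotation case,
$$\|\Pi_2\|\,\|\Pi_1\|\leq C\Big(1+\frac1{\lambda\Delta(u)}\Big)\|\Pi\|.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $e$ be a standard basis vector of $\R^2$, and let $\pi\Theta_e(u)$ be a continuous argument of $\Pi(u)e$. Then $Z$ is the union of the level sets $\{\Theta_e=k/2\}$, over $k\in\Z$ and the two choices of $e$.

Let $z_j$ be the image of $e$ after the steps $0,\dots,j$. All the matrices have determinant one, so
$$\frac{\partial\Theta_e}{\partial u_j}=\frac{\det(z_j,G'(0)z_j)}{\pi|\Pi(u)e|^2}.$$
In the rotation case the numerator is $\pi|z_j|^2$. In the Schr\"odinger case it is $\lambda$ times the square of the second coordinate of $z_j$, which cannot vanish for both $j=0$ and $j=1$. Thus $\Theta_e$ increases strictly when all coordinates of $u$ increase.

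Suppose that $u+sb$ and $u+s'b$ are within $r$ of points $u'$ and $u''$ of the same level set. If $s'-s>2r/\eta$, then $u''>u'$ in every coordinate, which is impossible. So each level set accounts for a set of $s$ of diameter at most $2r/\eta$.

Only the level sets meeting $u+[-1,2]^{2n}$ matter. As $u_j$ runs over an interval of length $3$, the vector $z_j$ turns by at most $3\pi$. Linear maps commute with the half turn, so $\Theta_e$ changes by at most $3$. Hence at most $12n+1$ level sets matter for each $e$.

(b) Assume $\Delta=\Delta(u)>0$. Choose standard basis vectors $e,e'$ such that $z=\Pi_1e$ and $z'=\Pi_2^{-1}e'$ satisfy $|z|\geq\|\Pi_1\|/\sqrt2$ and $|z'|\geq\|\Pi_2\|/\sqrt2$. The number $F=\det(z,z')=\det(\Pi e,e')$ is, up to sign, an entry of $\Pi$. It does not vanish when one coordinate of $u$ is changed by less than $\Delta$.

In the rotation case, changing $u_{n-1}$ rotates $z$ and fixes $z'$. So $|F|\geq|z||z'|\sin\pi\Delta$.

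In the Schr\"odinger case write $z=(z^1,z^2)$ and $z'=(z'^1,z'^2)$. The function $F$ is affine in $u_{n-1}$ with slope $-\lambda z^2z'^2$, and affine in $u_n$ with slope $-\lambda z^1z'^1$. Both slopes have modulus at most $|F|/\Delta$. Hence
$$|z||z'|\leq|F|+|\langle z,z'\rangle|\leq\Big(1+\frac2{\lambda\Delta}\Big)|F|.$$
In both cases we conclude by $|F|\leq\|\Pi\|$.
\end{proof}

\section{\textbf{Continuity and uniform positivity}}

Write $\Delta_n(x,\omega)$ for the value of $\Delta$ at $u_j=w(\varphi(T_p^jx))$. The plan is as follows.
\begin{enumerate}
\item Reduce the parameters to a finite net.
\item Use Proposition \ref{p.dec}, with $K$ large enough to pay for the net, to show that $\Delta_n$ is rarely small at any parameter.
\item Bound $L_n-L_{2n}$ and sum over dyadic scales.
\item Show that the distribution of $v$ is H\"older continuous.
\item Compute $L_n$ at an initial scale which is a small power of the coupling.
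\end{enumerate}

\subsection{\textbf{Proof of Theorem B}}
Let $V$ bound $|v_p|$ for all $p$ and all $w$ in the support of $\PP$. These $w$ also have a common Lipschitz constant. For an integer $m\geq1$, let $\Omega_m$ be the set of $\omega$ with
$$0\leq t\leq1,\ \ 1\leq\sigma\leq e^m,\qquad\text{or}\qquad|E|\leq(V+4)e^m,\ \ e^{-m}\leq\lambda\leq e^m.$$
On $\Omega_m$ we have $\ln\|A\|\leq Cm$. Other values of $t$ need not be considered, because $R_{s+1}=-R_s$. If $\lambda\leq e^m$ and $|E|>(V+4)e^m$, then $\Delta_n\equiv\frac12$ by \eqref{e.spec}.

\medskip\noindent\textit{Step} 1. We claim that for $\omega,\omega'\in\Omega_m$ with $|\omega-\omega'|\leq1$,
\begin{equation}\label{e.stab}
|\Delta_n(x,\omega)-\Delta_n(x,\omega')|\leq e^{C(n+m)}|\omega-\omega'|^\theta,
\end{equation}
and that for a single system the factor can be replaced by $e^{Cm}$.

By \eqref{e.fam}, the vectors $u$ and the matrices $A^0_{(j)}$ for the two parameters differ by at most a quantity of this form. So it suffices to start from a point $\tilde u'\in Z(\omega')$ with bounded coordinates and to find an equally close point $\tilde u\in Z(\omega)$.

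In the Schr\"odinger case define $\tilde u$ by
$$E-\lambda\big(g_p(T_p^jx)+\tilde u_j\big)=E'-\lambda'\big(g_{p'}(T_{p'}^jx)+\tilde u_j'\big).$$
Then the two products are equal.

In the rotation case, the product for $(\omega',\tilde u')$ carries a coordinate axis to a coordinate axis through a sequence of lines. Choose each $\tilde u_j$ so that the product for $(\omega,\tilde u)$ passes through the same lines. Two matrices $A,A'\in SL(2,\R)$ send a given line to lines at an angle at most $\pi\|A\|\,\|A-A'\|$. So we can take $|\tilde u_j-\tilde u_j'|\leq C_0e^m\|A^0_{(j)}(\omega)-A^0_{(j)}(\omega')\|$. This proves \eqref{e.stab}.

\medskip\noindent\textit{Step} 2. For $n\geq2$ and $m\geq1$ define $r=r_{n,m}$ by
$$\ln(1/r)=C_3(n^{1-\kappa}\ln n+m).$$
We claim that if $C_3$ is large, then for almost every $w$ and all but finitely many pairs $(n,m)$,
\begin{equation}\label{e.wegner}
\mu\{x:\Delta_n(x,\omega)\leq r_{n,m}\}\leq2/n\qquad\text{for all }\omega\in\Omega_m.
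\end{equation}

By \eqref{e.stab}, it suffices to prove this bound with $2r$ in place of $r$ on a net in $\Omega_m$ of cardinality at most
$$\exp\big(C_2(n+m+\ln(1/r))\big).$$
Here $C_2\geq1$ does not depend on $C_3$. For a single system the term $n$ is absent.

Take $K=\lceil4C_2\rceil$ for a single system and $K=\lceil4C_2n^\kappa\rceil$ otherwise. At a point of the net apply Proposition \ref{p.dec} on $(X,\mu)$, with $N=2n$, the block $\varphi(T_p^jx)$, $0\leq j<2n$, the set $\CR=\{\Delta\leq2r\}$, and $\epsilon=1/n$. For both values of $\kappa$,
$$D\leq(2nK)^{1/d}\leq Cn^{1-\kappa}.$$
Let $\tau=(\delta/4)^{dD}$. By Lemma \ref{l.remez}, \eqref{e.law} and the invariance of $\mu$, the set in assumption (i) has measure at most $2nC_0(dD\delta)^\theta$. This is at most $1/n$ for $\delta=n^{-C}$. So (i) holds with $\tau\geq e^{-CD\ln n}$. Assumption (ii) holds with $\beta=Cnr$, by Lemma \ref{l.mono}(a). If $C_3$ is large, the probability of failure at one point of the net is therefore at most
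$$\big(e^{CD\ln n}r\big)^K\leq r^{K/2}.$$

Since $K\geq4C_2$, the sum over the net is at most $e^{C_2(n+m)}r^{K/4}$, or $e^{C_2m}r^{K/4}$ for a single system. For large $C_3$, both are at most $n^{-2}e^{-m}$. The Borel--Cantelli lemma proves the claim.

\medskip\noindent\textit{Step} 3. Fix such a $w$. By the invariance of $\mu$,
$$2n(L_n-L_{2n})=\int_X\ln\frac{\|A_n(T_p^nx)\|\,\|A_n(x)\|}{\|A_{2n}(x)\|}\,d\mu.$$
Let $\omega\in\Omega_m$. Where $\Delta_n>r$, Lemma \ref{l.mono}(b) bounds the integrand by $C+m+\ln(1/r)$. Everywhere it is at most $Cnm$. So \eqref{e.wegner} gives
\begin{equation}\label{e.dyadic}
L_n-L_{2n}\leq C\big(n^{-\kappa}\ln n+m/n\big).
\end{equation}
After enlarging $C$ in a way that depends on $w$, this also holds for the finitely many exceptional pairs $(n,m)$. It holds as well for the large energies left out of $\Omega_m$, where $\Delta_n\equiv\frac12$.

Take $m=\lfloor m(\omega)\rfloor$ and sum \eqref{e.dyadic} over $n,2n,4n,\dots$. This gives the estimate of Theorem B. Each $L_n$ is continuous in $\omega$ by \eqref{e.fam}, and $L_n\to L$ locally uniformly. So $L$ is continuous. \qed

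\subsection{\textbf{Proof of Theorems A and A$'$}}\

\medskip\noindent\textit{Step} 4. We claim that there is $0<\gamma<1$ such that, for almost every $w$,
\begin{equation}\label{e.holder}
\mu\{x:|v_p(x)-y|\leq r\}\leq C(w)r^\gamma\qquad\text{for all }p\in\CP,\ y\in\R,\ r>0.
\end{equation}
It suffices to treat small dyadic $r$, and to prove the bound with $2r$ on a net of at most $Cr^{-l/\theta-1}$ pairs $(p,y)$.

Fix an integer $K\geq2(l/\theta+2)$. Apply Proposition \ref{p.dec} with $N=1$, the block $\varphi(x)$, the set $\CR=\{|g_p(x)+u-y|\leq2r\}$, and $\epsilon=r^\gamma$. Now $D$ is a constant and $\beta=4r$. Lemma \ref{l.remez} and \eqref{e.law} give (i) with $\tau=c\,\epsilon^{dD/\theta}$. If $\gamma$ is small, the probability of failure at one point of the net is at most $Cr^{K/2}$. The sum over the net is at most $Cr$, and the Borel--Cantelli lemma gives \eqref{e.holder}.

\medskip\noindent\textit{Step} 5. Fix $w$ satisfying \eqref{e.holder} and Theorem B with $B_p=\mathrm{Id}$. In the Schr\"odinger case let $\Lambda=\lambda$ and $\hat A=A$. In the Szeg\H o case let $\Lambda=\sigma$, and conjugate \eqref{e.sz} by $\diag(\sigma^{1/2},\sigma^{-1/2})$ to get
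$$\hat A=\begin{pmatrix}\sigma\cos\pi(v+t)&-\sin\pi(v+t)\\\sin\pi(v+t)&\sigma^{-1}\cos\pi(v+t)\end{pmatrix}.$$
The conjugation preserves $L$ and changes $L_n$ by at most $n^{-1}\ln\Lambda$.

In both cases let $a(x)$ be the upper left entry of $\hat A(x)$. The other entries have modulus at most $1$. Since $v$ is bounded, \eqref{e.holder} gives
\begin{equation}\label{e.a}
\mu\{|a|\leq s\}\leq C(s/\Lambda)^\gamma\qquad\text{for all }s>0.
\end{equation}
Put $I=\int\ln|a|\,d\mu$. We must show that $|L-I|\leq C\Lambda^{-c}$ for large $\Lambda$.

For the upper bound, $\|\hat A\|\leq|a|+2$ gives
$$L-I\leq\int_X\ln\Big(1+\frac2{|a|}\Big)d\mu=\int_0^\infty\frac{2\mu\{|a|<s\}}{s(s+2)}\,ds\leq C\Lambda^{-\gamma}.$$

For the lower bound let $\Lambda\geq9$. Let $X_n$ be the set of $x$ with $|a(T_p^jx)|\geq\sqrt\Lambda$ for $0\leq j<n$. When $|a|\geq3$, the matrix $\hat A$ preserves the cone $\{|z^2|\leq|z^1|\}$ and multiplies $|z^1|$ there by at least $|a|-1$. Hence
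$$\ln\|\hat A_n(x)\|\geq\sum_{j<n}\ln|a(T_p^jx)|-2n\Lambda^{-1/2}\qquad\text{for }x\in X_n.$$
In the Schr\"odinger case with $|E|\geq(V+1)\lambda$, we have $X_n=X$ for all $n$, and we are done.

In all other cases $|a|\leq C\Lambda$. So for every $x$,
$$\ln\|\hat A_n(x)\|\geq0\geq\sum_{j<n}\ln|a(T_p^jx)|-n\ln(C\Lambda).$$
By \eqref{e.a}, $\mu(X\setminus X_n)\leq Cn\Lambda^{-\gamma/2}$. Integrating and applying Theorem B, we find
$$L\geq I-2\Lambda^{-1/2}-Cn\Lambda^{-\gamma/2}\ln\Lambda-C\Big(\frac{\ln n}{n^\kappa}+\frac{\ln\Lambda}n\Big).$$
The choice $n=\lceil\Lambda^{\gamma/4}\rceil$ proves both asymptotic formulas, for any $c<\gamma\kappa/4$.

Finally, \eqref{e.a} gives $I\geq\ln\Lambda-C$. So $L\geq\ln\Lambda-C$ for large $\Lambda$. Since $L\geq0$, this holds for all $\Lambda$ after enlarging $C$. \qed

\section{\textbf{Anderson localization}}

In this section we prove Theorem C. As in \cite{bg}, the proof eliminates double resonances. We do this by varying $w$ instead of a frequency.

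Fix $\lambda$ and the Diophantine orbit $(x_j)$. Constants may depend on both. Energies range over a compact interval which contains the spectrum of $H_x$ for every $w$ in the support of $\PP$. Write $L(E)$ for the exponent and put
$$f_k(y)=\frac1k\ln\|A_k(y)\|,\qquad\ell(J)=\ln\|A_{|J|}(x_{\min J})\|,$$
where $J$ is an integer interval. If $J$ has even length and halves $J',J''$, put
$$\delta(J)=\ell(J')+\ell(J'')-\ell(J)\geq0.$$

Let $0<c_1\leq c_0$ be a small constant. For a power $N$ of $2$, let $k_1=k_1(N)$ be the largest power of $2$ not exceeding $N^{c_1}$. For an integer $n$ of large modulus, let $N=N(n)$ be the power of $2$ with $|n|/2<N\leq|n|$, and put
$$W_n=[n-N/2,\ n+N/2),\qquad\langle f\rangle_n=\frac1N\sum_{j\in W_n}f(x_j).$$
The $2k_1$-neighborhood of $W_n$ lies in $[-3N,3N]\setminus\{0\}$.

\subsection{\textbf{Growth along one orbit}}
\begin{lemma}\label{l.orbit}
If $c_1$ is small, then for almost every $w$,
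$$\min\big(\langle f_{k_1}\rangle_n,\langle f_{2k_1}\rangle_n\big)\geq L(E)-o(1)\qquad\text{as }|n|\to\infty,$$
uniformly in $E$.
\end{lemma}

\begin{proof}
Let $k_0$ be the least power of $2$ which is at least $(\ln N)^{9/10}$. Let $k\in[k_0,k_1]$ be a power of $2$. We apply Proposition \ref{p.dec} to the uniform measure on $W_n$. The block of $j$ is $x_j,\dots,x_{j+2k-1}$, and we take $K=\lceil\sqrt k\,\rceil$ and $\epsilon=1/k$. Then $D\leq Ck^{3/4}$.

To check (i), we use the following covering theorem \cite[Corollary 9.6]{b2}. A semialgebraic subset of $[0,1]^d$ of degree $q\geq2$ and measure less than $h^d$ can be covered by $q^{C}h^{1-d}$ balls of radius $h$, where $C=C(d)$.

Let $h=k^{-C'}$, and let $4\tau$ be the threshold in Lemma \ref{l.remez} for which the measure bound equals $h^d/2$. Then $\tau\geq e^{-CD\ln k}$. For large $k$, any $Q\in\CQ_D$ is within $\tau$ on $[0,1]^d$ of its Taylor polynomial $\tilde Q$ of degree $k$. The set $\{|\tilde Q|^2\leq4\tau^2\}$ contains $\{|Q|<\tau\}$, has degree at most $2k$, and has measure less than $h^d$. The covering theorem and (D1) give
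$$\#\{|j|\leq3N:|Q(x_j)|<\tau\}\leq k^Ch^{1-d}\big(Nh^d+N^{1-c_0}\big)\leq\frac N{2k^2},$$
if first $C'$ is chosen large and then $c_1$ small. Each site belongs to at most $2k$ blocks, so (i) holds.

Take $r=\exp(-k^{4/5})$ and $\CR=\{\Delta\leq2r\}$. By Lemma \ref{l.mono}(a), the probability in Proposition \ref{p.dec} is at most $r^{K/2}$ for each energy. By \eqref{e.spec}, a net of $C/r$ energies suffices to control $\{\Delta\leq r\}$ at all energies. The total probability is at most
$$\exp(-k^{13/10}/4)\leq\exp\big(-(\ln N)^{1.17}/4\big),$$
which is summable over $k$ and $n$.

So almost surely, for large $|n|$, all these $k$ and all $E$, at most $2N/k$ of the blocks have $\Delta\leq r$. Lemma \ref{l.mono}(b) gives $\delta([j,j+2k))\leq Ck^{4/5}$ for the other blocks, and $\delta([j,j+2k))\leq Ck$ always. Shifting $W_n$ by $k$ changes $\langle f_k\rangle_n$ by at most $Ck/N$. Hence
$$\langle f_k\rangle_n-\langle f_{2k}\rangle_n\leq Ck^{-1/5}+Ck/N.$$
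The sum of the right side over dyadic $k\in[k_0,k_1]$ is $o(1)$.

Finally, $f_{k_0}$ is bounded and H\"older, with a fixed exponent and constant $e^{Ck_0}=N^{o(1)}$. Apply (D1) to a partition of $\T^d$ into cubes of side about $N^{-c_0/(2d)}$. This gives $\langle f_{k_0}\rangle_n=L_{k_0}(E)+o(1)\geq L(E)-o(1)$.
\end{proof}

\subsection{\textbf{Elimination of double resonances}}
For a power $N$ of $2$, put
$$\rho=k_1^{-1/2},\qquad m(J)=\#\{j\in J:\dist(x_j,x_0)\leq\rho\}.$$
Since $d\geq2$ and $c_1\leq c_0$, condition (D1) gives
\begin{equation}\label{e.visits}
m([-3N,3N])\leq CN\rho^2.
\end{equation}
Let $M=\lceil5/c_1\rceil$.

\begin{lemma}\label{l.double}
There is $C_4$ such that, for almost every $w$, the following holds for all large dyadic $N$. Let $I\subset[-N^M,N^M]$ be an interval containing $0$. Let $\psi$ be a unit eigenvector of $H_I$ with eigenvalue $E'$ and $|\psi(0)|\geq N^{-3M}$. Then every interval $J\subset[-3N,3N]\setminus\{0\}$ satisfies
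$$\dist(E',\spec H_J)\geq\exp\big(-C_4(m(J)+1)\rho^{-1}\ln N\big).$$
\end{lemma}

\begin{proof}
Fix $I$ and $J$, and let $m=m(J)$ and $R=\lceil1/\rho\rceil$. The trigonometric polynomials
$$\chi(y)=\frac1d\sum_{i=1}^d\sin^2\pi y_i,\qquad\Phi(y)=\prod_{i=1}^d\Big(\frac{\sin\pi Ry_i}{R\sin\pi y_i}\Big)^2$$
take values in $[0,1]$. Also $\Phi(0)=1$, and $\Phi(y)\leq\frac14$ if $\dist(y,0)\geq\rho$. For an integer $q$ let
$$P(y)=\Phi(y-x_0)^q\prod_{j\in J,\ \dist(x_j,x_0)\leq\rho}\chi(y-x_j).$$
Then $0\leq P\leq1$, and $P(x_j)\leq4^{-q}$ for all $j\in J$. By (D2), $P(x_0)\geq N^{-Cm}$. Choose $q\leq C(m+1)\ln N$ so that $4^{-q}\leq N^{-10M-10}P(x_0)$.

The frequencies of $P$ have norm at most $D=qR+m$. Put $\zeta=e^{-C_1D}$ and $r=\lambda\zeta4^{-q}$. Then $\ln(1/r)\leq C_4(m+1)\rho^{-1}\ln N$ for a suitable $C_4$.

Replace $w$ by $f+s\zeta P$, where $f$ is any continuous function and $0\leq s\leq1$. The eigenvalues of $H_J$ move by at most $r$. The eigenvalues $E_i(s)$ of $H_I$ are simple and analytic in $s$. With $\psi_i$ the corresponding unit eigenvector,
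$$\frac{dE_i}{ds}=\lambda\zeta\sum_{j\in I}P(x_j)|\psi_i(j)|^2\geq\lambda\zeta P(x_0)|\psi_i(0)|^2\geq0.$$
Consider the set of $s$ for which $|\psi_i(0)|\geq N^{-3M}$ and $E_i(s)$ is within $r$ of a given eigenvalue branch of $H_J$. On this set the nondecreasing function $E_i$ lies in a fixed interval of length $4r$. So the set has measure at most
$$\frac{4r}{\lambda\zeta P(x_0)N^{-6M}}\leq4N^{-4M-10}.$$
There are at most $CN^{3M+3}$ choices of $I$, $J$ and the two eigenvalue indices. We conclude by Lemma \ref{l.shift} with $K=1$ and the Borel--Cantelli lemma.
\end{proof}

\subsection{\textbf{Proof of Theorem C}}
By the Shnol--Berezanskii theorem, for spectrally almost every $E$ the equation $H_xu=Eu$ has a nonzero real solution with $|u(n)|\leq C(1+|n|)$. It suffices to show that such a solution decays exponentially if $L=L(E)>0$.

The shifts of a Diophantine orbit are Diophantine. So we may assume that $w$ satisfies Lemmas \ref{l.orbit} and \ref{l.double} for all these shifts, and then that $u(0)=1$. Put $U_n=(u(n),u(n-1))$.

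For $\Pi_1,\Pi_2\in SL(2,\R)$ and $z\in\R^2$ we have
$$|z|\,\|\Pi_2\Pi_1\|\leq|\Pi_2z|\,\|\Pi_1\|+\|\Pi_2\|\,|\Pi_1^{-1}z|.$$
To see this for a unit vector $z$, insert $\mathrm{Id}=zz^{\mathsf T}+z^\perp(z^\perp)^{\mathsf T}$ between $\Pi_2$ and $\Pi_1$, and use $|\Pi_1^{\mathsf T}z^\perp|=|\Pi_1^{-1}z|$. Thus for $J'=[i,n)$ and $J''=[n,i')$,
\begin{equation}\label{e.decay}
|U_n|\leq(|U_i|+|U_{i'}|)\exp\big(\max\{\ell(J'),\ell(J'')\}-\ell(J'\cup J'')\big).
\end{equation}

\medskip\noindent\textit{Step} 1. We first record upper bounds. Cut an interval $J$ into blocks of a fixed length $k$, and average over the $k$ possible offsets. This gives
$$\ell(J)\leq L|J|+\sum_{j\in J}(f_k-L)_+(x_j)+Ck.$$
The function $(f_k-L)_+$ is continuous, and its integral tends to $0$ as $k\to\infty$ by Kingman's theorem. The orbit is equidistributed. Letting first $N$ and then $k$ tend to infinity, we get
\begin{gather}
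\ell(J)\leq L|J|+o(N)\quad\text{for all intervals }J\subset[-3N,3N],\label{e.up1}\\
\langle(f_{k_1}-L)_+\rangle_n+\langle(f_{k_1}\circ T^{k_1}-L)_+\rangle_n=o(1).\label{e.up2}
\end{gather}

\medskip\noindent\textit{Step} 2. Next we approximate $E$ by an eigenvalue. By Lemma \ref{l.orbit} and \eqref{e.up2}, the average over $j\in W_n$ of
$$\ell([j,j+2k_1))-\max\{\ell([j,j+k_1)),\ \ell([j+k_1,j+2k_1))\}$$
is at least $(L-o(1))k_1$. So by \eqref{e.decay}, for large $|n|$ there is $n'$ of the same sign as $n$ with $|n'|\leq2|n|$ and $|U_{n'}|\leq\exp(-|n|^{c_1/2})$.

Now let $N$ be any large power of $2$, and apply this with $n=\pm N^M/2$. We obtain $n_-<0<n_+$ with $|n_\pm|\leq N^M$ and $|U_{n_\pm}|\leq e^{-N^2}$. Let $u_I$ be the restriction of $u$ to $I=[n_-,n_+)$. Then $\|(H_I-E)u_I\|\leq2e^{-N^2}$.

Hence the component of $u_I$ along the eigenvectors of $H_I$ with $|E'-E|>e^{-N}$ has norm less than $\frac12$. We have $u(0)=1$ and $\|u_I\|\leq CN^{3M/2}$. By the Cauchy--Schwarz inequality, some unit eigenvector with $|E'-E|\leq e^{-N}$ satisfies $|\psi(0)|\geq cN^{-2M}\geq N^{-3M}$.

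Lemma \ref{l.double} applies to $E'$. By \eqref{e.visits}, its lower bound is $e^{-o(N)}$, so half of that bound holds for $E$. Now \eqref{e.spec} and Lemma \ref{l.mono}(b) give
\begin{equation}\label{e.loss}
\delta(J)\leq C(m(J)+1)\rho^{-1}\ln N
\end{equation}
for every interval $J\subset[-3N,3N]\setminus\{0\}$ of even length.

\medskip\noindent\textit{Step} 3. Let $|n|$ be large and $N=N(n)$. For $0\leq i<k_1$, cut $W_n+i$ into $N/k_1$ intervals of length $k_1$, and sum $\ell$ over them. The average of these sums over $i$ is $N\langle f_{k_1}\rangle_n$. By Lemma \ref{l.orbit}, we can choose $W=W_n+i$ for which the sum is at least $(L-o(1))N$.

This sum exceeds $\ell(W)$ by exactly $\sum_J\delta(J)$, where $J$ runs over the dyadic subintervals of $W$ of length at least $2k_1$. There are fewer than $N/k_1=N\rho^2$ of them, and each site lies in at most $\log_2N$ of them. By \eqref{e.visits} and \eqref{e.loss},
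$$\sum_J\delta(J)\leq CN\rho(\ln N)^2=o(N).$$
So $\ell(W)\geq(L-o(1))N$.

Split $W$ at the site $n$. By \eqref{e.up1}, each of the two parts has $\ell\leq(L/2+o(1))N$. Then \eqref{e.decay} and $N>|n|/2$ give
$$|U_n|\leq CNe^{-(L/2-o(1))N}\leq e^{-L|n|/5}$$
for all large $|n|$. \qed

\section{\textbf{Discussion}}

The assumption $d\geq2$ enters Theorem B through one comparison. A cancellation between two blocks of length $n$ lowers the exponent by a definite amount only if it is accurate to $e^{-cn}$. Separating a bounded number of such blocks costs a perturbation of size $\exp(-Cn^{1/d}\ln n)$. For $d\geq2$ this perturbation is large enough to destroy the cancellation. For $d=1$ it is not, and our method gives nothing.

The same comparison improves the log-H\"older bound of Craig and Simon \cite{crs} for the density of states measure $dN$. Take a single ergodic system, a typical $w$ and a fixed $\lambda$. By \eqref{e.spec} and \eqref{e.wegner}, a box of length $2n$ has an eigenvalue within $\exp(-Cn^{1/d}\ln n)$ of $E$ with probability at most $2/n$. Cutting the line into such boxes changes the eigenvalue count per site by $O(1/n)$. Hence, for all $E$ and all small $r$,
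$$dN([E-r,E+r])\leq C\Big(\frac{\ln\ln(1/r)}{\ln(1/r)}\Big)^d.$$

Our theorems say nothing about a prescribed potential, such as a cosine, and the proof uses infinitely many Fourier coefficients. Two questions remain. The first is whether finitely many parameters are enough. For example, given a smooth Morse potential over a Diophantine translation of $\T^d$, is the exponent positive at all energies for most large $\lambda$? The second concerns Remark \ref{r.null}, where the base maps are only measurable. If $T$ is an analytic volume preserving diffeomorphism, is the exponent uniformly positive at large coupling for \emph{every} nonconstant analytic potential?

\end{document}
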